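\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\widetilde O}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\SE}{\mathrm{SE}}
\newcommand{\NW}{\mathrm{NW}}
\newcommand{\NE}{\mathrm{NE}}

\begin{document}
\title[The Arratia--Steele formula fails for large alphabets]{The Arratia--Steele formula for longest common subsequences fails for every large alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arratia and Steele conjectured that the Chv\'atal--Sankoff constant $\gamma_k$ of a $k$-letter alphabet equals $2/(1+\sqrt k)$, the time constant of the solvable model with independent matches. We prove that $k^{3/2}\big(2/(1+\sqrt k)-\gamma_k\big)$ converges to a constant in $[1/8,1]$, given by an integral for the stationary Hammersley process. The conjecture is therefore false for all sufficiently large $k$. The proof attaches the invariant boundary of the solvable model to the random words and computes the resulting defect in the growth rate.
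\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The model in brief}
We study the longest common subsequence of two random words, viewed as a last passage time. Let $X_1,X_2,\dots$ and $Y_1,Y_2,\dots$ be independent and uniform on $\{1,\dots,k\}$. The \emph{cell} $(i,s)$ is the unit square with upper right corner $(i,s)$, and its weight is
\[
\omega_{i,s}=\one\{X_i=Y_s\}.
\]
Paths in $\Z_+^2$ move by $e_1$, $e_2$ or $e_1+e_2$. A diagonal move collects the weight of the cell it crosses. For $v\le v'$ let $L(v,v')$ be the largest weight of a path from $v$ to $v'$, and put $L(v)=L(0,v)$. Thus $L(m,n)$ is the length of a longest common subsequence of $X_1\cdots X_m$ and $Y_1\cdots Y_n$. We call this the \emph{word model}. Chv\'atal and Sankoff \cite{CS} showed that
\[
\gamma_k=\lim_{n\to\infty}n^{-1}\E L(n,n)=\sup_n n^{-1}\E L(n,n)
\]
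exists. Its value is unknown for every $k\ge2$.

In the \emph{Bernoulli model}, also called Bernoulli matching or the discrete Hammersley process, the weights are independent Bernoulli$(1/k)$ variables. This model is exactly solvable, and the two models agree to leading order in $k$.

\begin{theorem}[Sepp\"al\"ainen \cite{Se}; Kiwi, Loebl and Matou\v sek \cite{KLM}]\label{thm:known}
In the Bernoulli model, $n^{-1}\E L(n,n)\to 2/(1+\sqrt k)$. In the word model, $\gamma_k\sqrt k\to2$ as $k\to\infty$.
\end{theorem}

\subsection{The Arratia--Steele conjecture}
The conjecture states that $\gamma_k=2/(1+\sqrt k)$; see \cite{St} and \cite[\S6.8]{Pe}. In other words, the dependence among the weights should have no effect on the time constant. Simulations speak against this \cite{BdM,BC}. Lueker \cite{Lu} refuted the case $k=2$ with the computer-assisted bound $\gamma_2\le0.826280$. The upper bounds for larger alphabets, such as those of \cite{Da}, lie above the conjectured value. To our knowledge no case with $k\ge3$ had been decided.

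We prove in Theorem \ref{thm:main} that
\[
\gamma_k=\frac{2}{1+\sqrt k}-\frac{c_*+o(1)}{k^{3/2}},\qquad \frac18\le c_*\le1 .
\]
So the conjecture fails for all but finitely many $k$, and its error is determined to leading order. We do not compute a threshold for $k$, and small alphabets with $k\ge3$ remain undecided.

The starting point is the boundary method, in the form used by Ciech and Georgiou \cite{CG} for a related Bernoulli potential. One couples the unknown passage time to an invariant boundary through a variational formula, computes the coupled quantity, and inverts the formula. For Hammersley-type processes such boundaries come from \cite{AD,Se,CaG,BEGG}. No explicit invariant boundary is known for the word model, so we use that of the Bernoulli model. The failure of invariance is then given by an exact formula. It is a sum over rectangles with three corners on optimal paths, and its terms have both signs.

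To evaluate the sum we need the local law of the passage times near an optimal path. For exponential last passage percolation, a law of this kind was found in \cite{MSZ}. We use a different argument, based on entropy production in the spirit of \cite{GPV}. The sign of $c_*$ then comes from Kreweras' enumeration of walks in a quadrant \cite{Kr,BM}.

\subsection{Organisation of the paper}
Section \ref{sec:inv} introduces the boundary and proves the exact formula. Section \ref{sec:word} states the main theorem and reduces it to a proposition about a strip of independent weights. That proposition is proved in Section \ref{sec:ber}, and the bounds on $c_*$ in Section \ref{sec:poi}. The appendices adapt known arguments so that they hold uniformly in $k$.

\subsection{Notation}
Set
\[
p=\frac1k,\qquad u=\frac1{1+\sqrt k},\qquad\text{so that}\quad \frac{1-u}{u}=\sqrt k .
\]
All asymptotics are for $k\to\infty$. We write $A\lesssim B$ or $A=\tO(B)$ when $|A|\le C(\log k)^CB$ for an absolute constant $C$.

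An event is \emph{negligible} if its probability is $O(k^{-C})$ for every $C$. Its complement holds \emph{with overwhelming probability} (w.o.p.). The variables we integrate have second moments polynomial in $k$, so negligible events are discarded without comment. Statements that hold w.o.p.\ for all intervals or boxes refer to those with coordinates at most $k^{13}$.

The natural unit of length is $\sqrt k$, and we write $\bar a=a\sqrt k$. A pair $v\le v'$ has \emph{sides} $(a,b)$ if $v'-v=(\bar a,\bar b)$. We use three scales,
\[
D=k^{10^{-5}},\qquad r=D^{24},\qquad T=r^{60},
\]
each rounded up so that $\bar D,\bar r,\bar T$ are integers. Note that $T^{10}\le k^{1/5}$.

By Chernoff's bound the following hold w.o.p. Among $\bar a$ consecutive letters, each letter occurs $\tO(1+a/\sqrt k)$ times, and $\tO(1+a^2)$ positions carry a repeated letter. A box with sides $(D,D)$ has total weight $\tO(D^2)$ in either model. A sum of $\bar a$ independent Bernoulli$(u)$ variables equals $(1-u)a+\tO(1+\sqrt a)$.

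\section{The invariant boundary}\label{sec:inv}

Let $S(0)=0$, and let $S$ have independent Bernoulli$(u)$ increments, independent of the weights. A nonzero increment of a function is called a \emph{step}. Fix a row $t$ and define
\[
g(v)=\max_{x\ge v_1}\{L(v,(x,t))-S(x)\},\qquad G=G_t=\max_{x\ge0}\{L(x,t)-S(x)\}.
\]
A path from $0$ to row $t$ is \emph{optimal} if it attains $G$. Two nonnegative quantities measure the distance from optimality:
\[
\delta(v)=G-L(v)-g(v),\qquad \Delta(v,v')=g(v)-g(v')-L(v,v').
\]
We call $\delta$ the \emph{deficit}. If $v$ ranges over the vertices $v\le v'$ of a lower row, then
\begin{equation}\label{eq:rec}
\delta(v')=\min_v\{\delta(v)+\Delta(v,v')\}.
\end{equation}

A vertex, or a horizontal or vertical edge, is \emph{pivotal} if it lies on an optimal path. For a vertex $v$ this means $\delta(v)=0$. For an edge from $v$ to $v'$ it means $L(v)+g(v')=G$. Put
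\begin{align*}
\cA_m&=\{x:\delta(x,t)\le m\},\qquad \rho_m=k^{-1/2}\operatorname{diam}\cA_m,\\
P&=\{i:\text{the edge from $(i-1,t)$ to $(i,t)$ is pivotal}\},\\
P_x&=\{s\le t:\text{the edge from $(x,s-1)$ to $(x,s)$ is pivotal}\}.
\end{align*}
The corresponding sets of letters are
\[
R_x=\{X_i:i\in P,\ i\le x\},\qquad Q_x=\{Y_s:s\in P_x\}.
\]
Suppose we insert a new letter after $X_x$ and give it a zero increment of $S$. Then $G$ increases by one if the letter is in $Q_x$, and is unchanged otherwise.

\begin{theorem}[Growth identity]\label{thm:growth}
In the word model, for all $k\ge2$ and $t\ge0$,
\[
\E G_{t+1}-\E G_t=u+\frac{(1-u)^2}{k^2}\,\E F_t,\qquad
F_t=\sum_{x\in\cA_0}\big(|Q_x\cap R_x|-p|Q_x||R_x|\big).
\]
\end{theorem}

The sets $\cA_m$ and $P$ depend only on $S$ and $h=L(\cdot,t)$. In the next two lemmas, $h$ is any bounded, nondecreasing, integer-valued function, fixed in advance.

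\begin{lemma}\label{lem:switch}
Let the increments of $S$ have any parameter $\theta\in(0,1)$. For every $f\ge0$,
\[
\E\sum_{j\in P}f\big(P\cap[1,j)\big)=\frac{1-\theta}{\theta}\,\E f(P).
\]
\end{lemma}

\begin{lemma}[Near maximisers]\label{lem:near}
Let $0\le h\le k^{11}$ and $0\le m\le k$.
\begin{enumerate}
\item[(a)] W.o.p.\ $\cA_m\subset[0,k^{12}]$, and $\cA_m$ is covered by $\tO((m+1)^2)$ intervals of length $\sqrt k$.
\item[(b)] $\P\{\rho_m>y\}\lesssim(m+1)y^{-1/2}$ for $1\le y\le k^2$.
\item[(c)] $\E|\cA_0|=\sqrt k+\tO(1)$.
\end{enumerate}
\end{lemma}

A \emph{down-right path} moves by $e_1$ or $-e_2$. Increments along such a path are recorded in absolute value.

\begin{lemma}[Burke property, cf.\ \cite{Se,BEGG}]\label{lem:burke}
Suppose the weights are independent.
\begin{enumerate}
\item[(a)] Give $L$ independent Bernoulli$(u)$ increments on the left and bottom sides of a box, and extend it to the box by the last passage recursion. Then its increments along every down-right path in the box are independent Bernoulli$(u)$.
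\item[(b)] The increments of $g$ along every down-right path in rows at most $t$ are independent Bernoulli$(u)$.
\end{enumerate}
\end{lemma}

Lemmas \ref{lem:near} and \ref{lem:burke} are proved in Appendix \ref{app:A}.

\begin{proof}[Proof of Lemma \ref{lem:switch}]
If $j\in P$, then $j-1\in\cA_0$ and $S$ has no step at $j$. Adding a step at $j$ makes $j-1$ the largest element of $\cA_0$ and replaces $P$ by $P\cap[1,j)$.

Conversely, suppose $j-1=\max\cA_0$. Then $S$ has a step at $j$ and $h$ does not. Removing this step leaves $G$ unchanged and puts $j$ in $P$. Adding a step multiplies probabilities by $\theta/(1-\theta)$, so summing over $j$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Write $R=\{X_i:i\in P\}$. We have $G_{t+1}-G_t=\one\{Y_{t+1}\in R\}$, so $\nu=\E G_{t+1}-\E G_t$ satisfies
\[
k\nu=\E|R|=\E\sum_{j\in P}(1-p|R_{j-1}|)-\E\sum_{j\in P}\big(\one\{X_j\in R_{j-1}\}-p|R_{j-1}|\big).
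\]
By Lemma \ref{lem:switch}, applied given the words, the first sum has mean $\sqrt k(1-\nu)$.

In the $j$th term of the second sum, delete $X_j$ and the $j$th increment of $S$. The reduced configuration has the original law and is independent of the deleted variables. Put $x=j-1$. Then $j\in P$ exactly when the deleted increment is zero and, in the reduced configuration, $x\in\cA_0$ and $X_j\notin Q_x$. In that case $R_x$ is the same in both configurations. Hence the second sum has mean
\[
(1-u)\,\E\sum_{x\in\cA_0}p\sum_{c\notin Q_x}\big(\one\{c\in R_x\}-p|R_x|\big)=-(1-u)p\,\E F_t .
\]
Solve for $\nu$, using $k+\sqrt k=k/(1-u)$.
\end{proof}

With a general parameter $\theta$, the bound $|R|\le|P|$ and Lemma \ref{lem:switch} give $\E L(m,n)-\theta m\le\E G_n\le np/\theta$. Take $\theta=\sqrt{np/m}$ if $np<m$, and use $L(m,n)\le m$ otherwise. This gives
\begin{equation}\label{eq:mean}
\E L(m,n)\le2\sqrt{mn/k}.
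\end{equation}

\section{Word model: The correction to the Bernoulli value}\label{sec:word}

We first define the constant. Let $B=[0,a]\times[0,b]$, with corners $\SW$, $\SE$, $\NW$, $\NE$. Take independent Poisson processes of unit intensity in $B$ and on each of its four sides. Let $L(v,v')$ be the length of a longest increasing chain of interior points strictly between $v$ and $v'$.

On the left and bottom sides, let $L(v)$ count the boundary points strictly between $\SW$ and $v$. On the top and right sides, let $g(v)$ count those strictly between $v$ and $\NE$. Extend both functions to $B$ by
\[
L(v)=\max_{v'\le v}\{L(v')+L(v',v)\},\qquad g(v)=\max_{v'\ge v}\{L(v,v')+g(v')\},
\]
with $v'$ on the respective sides. Define $\delta$ and $\Delta$ as before, with $G=\max_B(L+g)$. Consider the events
\begin{align*}
E_1&=\{\delta(\NW)=\delta(\SE)=\delta(\SW)=\delta(\NE)=0\},\\
E_2&=\{\delta(\NW)=\delta(\SE)=0,\ \delta(\SW)=\delta(\NE)=1,\ \Delta(\SW,\NE)=0\},
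\end{align*}
and set
\[
I_j=\int_0^\infty\!\!\int_0^\infty\P_{a,b}(E_j)\,da\,db,\qquad c_*=I_1-I_2 .
\]

\begin{theorem}\label{thm:main}
We have $1/8\le c_*\le1$ and
\[
\lim_{k\to\infty}k^{3/2}\Big(\frac2{1+\sqrt k}-\gamma_k\Big)=c_* .
\]
In particular, $\gamma_k<2/(1+\sqrt k)$ for all sufficiently large $k$.
\end{theorem}

The proof rests on two propositions. Both concern a local version of $F_t$ that is defined through the weights alone:
\[
F^D_t=\sum_{x\in\cA_0}\ \sum_{i\in P\cap(x-\bar D,x]}\ \sum_{s\in P_x\cap(t-\bar D,t]}(\omega_{i,s}-p).
\]
Let $\E^{t_0}$ refer to the \emph{hybrid model}. It has the weights of the word model in rows $s\le t_0$ and fresh independent Bernoulli$(p)$ weights above them. The following estimates are uniform in $k^8\le t_0\le k^{10}$.

\begin{proposition}\label{prop:local}
Uniformly in $t\in[t_0+\bar D,t_0+\bar T]$, we have $\E F_t=\E^{t_0}F^D_t+o(\sqrt k)$.
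\end{proposition}

\begin{proposition}\label{prop:strip}
The average of $\E^{t_0}F^D_t$ over $t\in[t_0+\bar D,t_0+\bar T]$ is $-(c_*+o(1))\sqrt k$.
\end{proposition}

We also need rough information on the word model, proved in Appendix \ref{app:B}.

\begin{lemma}\label{lem:rough}
For all $n$ and $k$,
\begin{equation}\label{eq:alex}
\gamma_k\le n^{-1}\E L(n,n)+2/n+\sqrt{2\log(n+1)/n}.
\end{equation}
Moreover, the following hold w.o.p.\ for $k^7\le t\le k^{11}$.
\begin{enumerate}
\item[(a)] For all $v\le v'$ with sides $(a,b)$,
\[
L(v,v')=2\sqrt{ab}+\tO\big(1+\sqrt{a+b}+k^{-1/8}(a+b)\big).
\]
\item[(b)] Every $x\in\cA_0$ satisfies $|x-t|\lesssim k^{-1/16}t$.
\item[(c)] Let $|x-t|\le k^{-1/20}t$, and consider a path of maximal weight from $0$ to $(x,t)$. Any two of its vertices have sides $(a,b)$ with
\[
|a-b|\lesssim1+(a+b)^{3/4}+k^{-1/20}(a+b).
\]
The path collects weight $\tO(1)$ in any $\sqrt k$ consecutive columns.
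\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bounds on $c_*$ follow from Theorem \ref{thm:sign} below. Put $n=k^{10}$. Cover all but $O(k^8)$ of the rows $t<n$ by disjoint intervals $[t_0+\bar D,t_0+\bar T]$. Each uncovered row changes $G$ by at most one. Since $G_0=0$, Theorem \ref{thm:growth} and the two propositions give
\begin{equation}\label{eq:Gn}
n^{-1}\E G_n=u-(c_*+o(1))k^{-3/2}.
\end{equation}

We now invert the variational formula for $G_n$. Taking $x=n$ and using \eqref{eq:alex} gives $n^{-1}\E G_n\ge\gamma_k-u-\tO(k^{-5})$. In the other direction, symmetry and superadditivity give
\[
2\E L(x,n)\le\E L(x+n,x+n)\le\gamma_k(x+n).
\]
By the bounded differences inequality, w.o.p.\ $L(x,n)-S(x)$ is within $\tO(\sqrt n)$ of its mean for all $x\le2n$. With Lemma \ref{lem:rough}(b) this yields
\[
n^{-1}\E G_n\le\gamma_k-u+k^{-1/20}|\gamma_k-2u|+\tO(k^{-5}).
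\]
Comparing both bounds with \eqref{eq:Gn} shows that $\gamma_k-2u=-(c_*+o(1))k^{-3/2}$.
\end{proof}

\subsection{Distant maximisers}
Let $F_t^+=\sum_{x\in\cA_0}(|Q_x\cap R_x|+p|Q_x||R_x|)$.

\begin{lemma}\label{lem:far}
For $k^8\le t\le2k^{10}$, we have $\E[F_t^+;\rho_0>\sqrt D]\lesssim\sqrt k\,D^{-1/4}$.
\end{lemma}

\begin{proof}
\emph{Inserting a column.} We first show that, for $1\le y\le k^2$,
\begin{equation}\label{eq:Q}
\E\Big[\sum_{x\in\cA_1}|Q_x|;\ \rho_1>y\Big]\lesssim k\,y^{-1/2}.
\end{equation}
On $\{x\in\cA_1,\rho_1>y\}$, insert after $X_x$ a letter of $Q_x$ with a zero increment of $S$. Each deficit on row $t$ increases by at most one. So in the new configuration $x\in\cA_2$ and $\rho_2>y$, and every optimal path collects weight in column $x+1$.

Thus $(1-u)p$ times the left side of \eqref{eq:Q} is at most $\E[N;\rho_2>y]$, where $N$ counts the $x\in\cA_2$ such that every optimal path collects weight in column $x+1$. Lemmas \ref{lem:near}(a) and \ref{lem:rough}(c) give $N\lesssim1$ w.o.p. Lemma \ref{lem:near}(b) now proves \eqref{eq:Q}. The same proof applies with $t-1$ rows.

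Since $|R_x|\le|\cA_0|\lesssim\sqrt k$, the terms $p|Q_x||R_x|$ are handled by \eqref{eq:Q} with $y=\sqrt D$.

\emph{Deleting a row.} Put $Z_y=\E[\sum_{x\in\cA_0}|Q_x\cap R_x|;\ y<\rho_0\le2y]$. Bound $|Q_x\cap R_x|$ by the number of $s\in P_x$ with $Y_s\in R_x$. For such an $s$, delete $Y_s$. The optimal path through the pivotal edge survives, so $G$ is unchanged. The old set $\cA_0$ is contained in the new set $\cA_1$.

In the reduced configuration, which has $t-1$ rows, let $V_x$ be the set of vertices of column $x$ that lie on an optimal path ending in $[x,x+2\bar y]$. Then $(x,s-1)\in V_x$, and $Y_s$ is one of the letters $X_i$ with $i\in\cA_1$. As $Y_s$ is independent of the reduced configuration,
\begin{equation}\label{eq:Z}
Z_y\le\E\Big[p|\cA_1|\sum_{x\in\cA_1}|V_x|;\ \rho_1>y\Big],
\end{equation}
where the right side refers to $t-1$ rows.

Let $y'=y^{3/4}+k^{-1/20}y$. Suppose $v\in V_x$ lies on an optimal path ending at $x'$, and let $(a,b)$ be the sides from $v$ to that endpoint. Lemma \ref{lem:rough} gives
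\[
b=a+\tO(y'),\qquad g(v)=2a-S(x')+\tO(y').
\]
The endpoints $x'$ are covered by $\tO(1)$ intervals of length $\sqrt k$. Hence $V_x$ is covered by $\tO(1)$ intervals of length $y'\sqrt k$, and $g$ takes $\tO(y')$ values on $V_x$.

Two pivotal vertices of a column with the same value of $g$ are joined by pivotal edges. Each letter occurs $\tO(1+y'/\sqrt k)$ times in the covering intervals. Therefore
\[
|V_x|\lesssim|Q_x|(1+y'/\sqrt k)+y'.
\]
By \eqref{eq:Q}, \eqref{eq:Z} and Lemma \ref{lem:near}, we get $Z_y\lesssim(\sqrt k+y')y^{-1/2}$.

Sum over dyadic $y$ between $\sqrt D$ and $k^{21/20}$. The result is $\tO(\sqrt k(D^{-1/4}+k^{-1/40}))$. On $\{\rho_0>k^{21/20}\}$ use $\sum_x|Q_x\cap R_x|\le|\cA_0|^2\lesssim k$. By Lemma \ref{lem:near}(b) this event contributes $\tO(k^{1/2-1/40})$.
\end{proof}

\subsection{Replacing a strip by independent weights}
For independent weights, the union bound $\P\{L(v,v')\ge q\}\le(e^2ab/q^2)^q$ shows that w.o.p.
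\begin{equation}\label{eq:first}
L(v,v')\le3\sqrt{ab}+\tO(1)\quad\text{for all $v\le v'$ with sides $(a,b)$.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let the word model and the hybrid model share $X$, $Y_1,\dots,Y_{t_0}$ and $S$. Put $h=L(\cdot,t_0)$. Let $W$ be the set of columns within $T^4\sqrt k$ of the smallest maximiser of $h-S$.

Consider an optimal path, in either model, that leaves row $t_0$ at $x$ and ends at $x+\bar a$. By Lemma \ref{lem:rough}(a) or \eqref{eq:first}, it collects at most $a/4+\tO(T)$ above row $t_0$. Meanwhile $S$ grows by at least $a/2-\tO(1)$. Since $G\ge\max(h-S)$, it follows that $a\lesssim T$ and that $(h-S)(x)$ is within $\tO(T)$ of its maximum. By Lemma \ref{lem:near}(b), with probability $1-\tO(1/T)$ all optimal paths of both models stay in $W$ above row $t_0$.

Given the shared variables, the rows above $t_0$ are independent in both models. Only $\tO(T^8)$ columns of $W$ carry a repeated letter. So the two laws of one row, restricted to $W$, are at total variation distance $\tO(pT^8)$. We can therefore couple the weights on $W\times(t_0,t]$ so that they agree with probability $1-\tO(T^9k^{-1/2})$. With the same probability, no two ones of this box share a row or a column.

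Let $\mathcal C$ be the intersection of these events, so $\P(\mathcal C^c)\lesssim1/T$. On $\mathcal C$ the two values of $F^D_t$ agree. In both models $|F_t^D|\lesssim D^2\sqrt k$ w.o.p. Hence $\E F^D_t=\E^{t_0}F_t^D+o(\sqrt k)$.

It remains to compare $F_t$ with $F_t^D$ in the word model. Among $\bar D$ consecutive letters all multiplicities are $\tO(1)$, so $|F_t^D|\lesssim F_t^+$. By Lemma \ref{lem:far} we may assume $\rho_0\le\sqrt D$. Lemma \ref{lem:rough}(c) then shows that the restrictions $i>x-\bar D$ and $s>t-\bar D$ are automatic. In particular $|F_t|\lesssim D^2\sqrt k$, so we may also assume $\mathcal C$.

Now each letter of $Q_x\cap R_x$ corresponds to exactly one cell with $\omega_{i,s}=1$. The numbers $|Q_x|$ and $|R_x|$ differ from $|P_x|$ and $|P\cap[1,x]|$ by $\tO(D^2)$. Thus $|F_t-F_t^D|\lesssim D^3$.
\end{proof}

\section{Bernoulli model: Local equilibrium near optimal paths}\label{sec:ber}

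This section proves Proposition \ref{prop:strip}. We work in the hybrid model and renumber row $t_0$ as row $0$. The \emph{strip} is $\Z_+\times[0,\bar T]$, and $g$ is built from $S$ on row $\bar T$.

By Lemma \ref{lem:burke}, the increments of $g$ on each row of the strip are distributed as those of $S$ and are independent of the weights below. So all the variables $F_t^D$ can be realised with this one function $g$, and Lemma \ref{lem:near} applies on every row.

Appendix \ref{app:B} shows that w.o.p., for all $v\le v'$ in the strip with sides $(a,b)$ and $a\le T^2$,
\begin{equation}\label{eq:kpz}
L(v,v')=2\sqrt{ab}+\tO\big(1+(a+b)^{1/3}\big).
\end{equation}
Together with \eqref{eq:first} and Lemma \ref{lem:burke}, this gives w.o.p.
\begin{equation}\label{eq:Delta}
\begin{aligned}
\Delta(v,v')&=(\sqrt a-\sqrt b)^2+\tO(1+\sqrt{a+b})&&\text{if }a\le T^2,\\
\Delta(v,v')&\ge a/2&&\text{if }a>T^2 .
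\end{aligned}
\end{equation}

\subsection{Shuffling the increments}
Call a vertex $z$ \emph{central} if it is at least $r^2\sqrt k$ rows from both boundaries of the strip. Consider the infinite staircase with segments of length $\bar r$ and lower left corners $z+j(\bar r,-\bar r)$, $j\in\Z$. Project it coordinatewise onto the strip, and call the resulting down-right path $\Gamma_z$. Every path across the strip meets $\Gamma_z$, so $G=\max_{\Gamma_z}(L+g)$.

The \emph{arms} of $z$ are the segments from $z$ to $z+\bar re_1$ and to $z+\bar re_2$. The rest of $\Gamma_z$ has two parts, each starting at the end of an arm. Let $M_z^+$ and $M_z^-$ be the maxima of $(L+g)(\cdot)-(L+g)(z)$ on these parts.

The \emph{local data} $\xi_z$ consist of $M_z^\pm$ and four sequences, namely the increments of $L$ and of $g$ on each arm. Let $\hat\xi_z$ be obtained by applying independent uniform permutations to the four sequences. Define
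\[
A_z=\{M_z^\pm\le r,\text{ and each of the four sequences has at most $2r$ steps}\}.
\]
This event is invariant under the permutations, and it implies $\delta(z)\le2r$. So Lemma \ref{lem:near}(a) gives, w.o.p.,
\begin{equation}\label{eq:mass}
\sum_z\one_{A_z}\lesssim r^2Tk .
\end{equation}
For comparison, the strip has about $Tk$ pivotal vertices.

\begin{lemma}\label{lem:shuffle}
Let $\Psi$ be a function of the local data with $|\Psi|\le1$ that vanishes outside $A_z$. Then, uniformly in $\Psi$,
\[
\Big|\sum_{z\text{ central}}\big(\E\Psi(\xi_z)-\E\Psi(\hat\xi_z)\big)\Big|\lesssim\frac{Tk}{r}.
\]
\end{lemma}

\begin{proof}
On $\Gamma_z$ the increments of $g$ are i.i.d.\ and independent of $L$. Permuting them does not change the law, so we only need to permute the increments of $L$.

\emph{Step 1: a window.} Put $h=L(\cdot,0)$ and $w=T^{4/5}$. In the definition of $g(x,0)$, use \eqref{eq:kpz}, \eqref{eq:first} and the bound $\tO(1+|a-T|^{1/2})$ for the fluctuation of $S$ between $x+\bar T$ and $x+\bar a$. Maximising over $a$ against the penalty $(\sqrt a-\sqrt T)^2$ gives, w.o.p.,
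\[
g(x,0)=2T-S(x+\bar T)+\tO(T^{1/3}).
\]
Let $x^*$ be the smallest maximiser of $h(x)-S(x+\bar T)$. The \emph{window} is $\{x:|x-x^*|\le\bar w\}$. Let $\mathcal G$ be the event that:
\begin{itemize}
\item every point where this function is within $T^{7/20}$ of its maximum lies in the interior of the window;
\item $2\bar T\le x^*\le k^{12}$, and $h$ has at most $T^{5/6}$ steps in the window.
\end{itemize}
The event $\mathcal G$ depends only on $(h,S)$. Lemmas \ref{lem:near}(b) and \ref{lem:rough}(b),(c) give $\P(\mathcal G^c)\lesssim T^{-1/20}\lesssim r^{-3}$. By \eqref{eq:mass} we may restrict to $\mathcal G$. There, w.o.p., $\delta(x,0)>r^3$ at the ends of the window and outside it.

\emph{Step 2: a model of small relative entropy.} Condition on $(h,S)\in\mathcal G$ and let $\Lambda=[x^*-2\bar T,x^*+2\bar T]\times[0,\bar T]$. Define $\tilde L$ on the bottom and left sides of $\Lambda$ as follows.
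\begin{itemize}
\item In the window, $\tilde L=h$.
\item On the next $\lceil\bar w\rceil$ edges to the right, it has no steps.
\item On the next $\lceil\bar w\rceil$ edges to the left, it has a step at every $\lfloor\sqrt k/2\rfloor$th edge.
\item Elsewhere its increments are fresh independent Bernoulli$(u)$ variables.
\end{itemize}
Extend $\tilde L$ to $\Lambda$ with the same weights as $L$. Let $\Q$ be the law under which all boundary increments are independent Bernoulli$(u)$. The law of $\tilde L$ has relative entropy $H_0\lesssim T^{5/6}$ with respect to $\Q$.

Put $\tilde\delta=G-\tilde L-g$ and follow it outwards from the window. Along the prescribed edges it has drift bounded below by a positive constant per $\sqrt k$ edges. So w.o.p.\ it drops by at most $\tO(1)$ and ends above $w/2$. After that it has no drift and varies by $\tO(\sqrt T)$. Hence $\tilde\delta>r^2$ on the bottom and left sides outside the window. By \eqref{eq:rec} and its analogue for $\tilde\delta$, w.o.p.
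\[
\tilde\delta\wedge r^2=\delta\wedge r^2\quad\text{on }\Lambda .
\]
By \eqref{eq:rec} and \eqref{eq:Delta}, every vertex with $\delta\le r^2$ lies in $\Lambda$, at distance at least $\bar T/3$ from its vertical sides.

Define the local data of $\tilde L$ using staircases projected onto $\Lambda$. On $A_z$, the local data are determined by vertices of deficit at most $4r$. So w.o.p.\ the events $A_z$ are the same for $L$ and $\tilde L$, and on them the local data agree. It suffices to treat $\tilde L$ and vertices $z$ whose arms are interior to $\Lambda$.

\emph{Step 3: entropy production.} For a projected staircase $\Gamma$, let $\eta$ denote the increments of $\tilde L$ on $\Gamma$. Under $\Q$ they are i.i.d., by Lemma \ref{lem:burke}(a). Let $\phi_\Gamma^2$ be the density of their actual law with respect to $\Q$, and let $H(\Gamma)\le H_0$ be its relative entropy.

Let $\Gamma'$ be the projection of the staircase shifted by $e_2$. The difference $H(\Gamma)-H(\Gamma')$ is the relative entropy of $\phi_\Gamma^2\Q$ with respect to $\phi_{\Gamma'}^2\Q$. Relative entropy dominates squared Hellinger distance, so
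\[
H(\Gamma)-H(\Gamma')\ge\E_\Q(\phi_\Gamma-\phi_{\Gamma'})^2 .
\]

At most $4\bar T$ cells lie between $\Gamma$ and $\Gamma'$. They all have weight zero with probability at least $1/2$. A given one of them is the only cell of weight one with probability at least $p/2$. Let $\Theta\eta$ be the increments on $\Gamma'$ when all these weights vanish.

Let $e$ be an edge of a horizontal arm that has no step, but has a step somewhere to its right in that arm. Let $\eta^e$ be obtained by moving the first such step to $e$. A single one in the cell above $e$ turns $\eta$ into $\Theta\eta^e$. Therefore
\begin{align*}
H(\Gamma)-H(\Gamma')\ge{}&\tfrac12\E_\Q\big(\phi_\Gamma(\eta)-\phi_{\Gamma'}(\Theta\eta)\big)^2\\
&+\tfrac p2\E_\Q\sum_e\big(\phi_\Gamma(\eta)-\phi_{\Gamma'}(\Theta\eta^e)\big)^2 .
\end{align*}
The configurations $\eta$ and $\eta^e$ have equal $\Q$-probability. Each configuration arises as $\eta^e$ in at most $4\bar T$ ways, and $8p\bar T\le1$. So the triangle inequality gives
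\[
p\,\E_\Q\sum_e\big(\phi_\Gamma(\eta)-\phi_\Gamma(\eta^e)\big)^2\le4\big(H(\Gamma)-H(\Gamma')\big).
\]
The staircases form $\bar r$ orbits under vertical shifts, and the right side telescopes along each orbit. Hence
\begin{equation}\label{eq:dir}
\sum_\Gamma\E_\Q\sum_e\big(\phi_\Gamma(\eta)-\phi_\Gamma(\eta^e)\big)^2\le4k\bar rH_0 .
\end{equation}
Horizontal shifts give the same bound for the vertical arms.

\emph{Step 4: from moves to permutations.} We use the Poincar\'e inequality for the Bernoulli--Laplace model \cite{DS}. If $\eta$ is a uniform $q$-subset of $\bar r$ sites, then
\[
\operatorname{Var}\phi\le\frac1{\bar r}\,\E\sum_{i\in\eta,\,j\notin\eta}\big(\phi(\eta\cup\{j\}\setminus\{i\})-\phi(\eta)\big)^2 .
\]
The two sets in a term are obtained from one $(q+1)$-set by removing two different elements. Removing consecutive elements gives a pair $(\eta,\eta^e)$. By telescoping and Cauchy--Schwarz,
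\[
\operatorname{Var}\phi\le\frac{2(q+1)^3}{\bar r}\,\E\sum_e\big(\phi(\eta)-\phi(\eta^e)\big)^2 .
\]

Write $\phi_z=\phi_{\Gamma_z}$, and let $\hat\eta$ be $\eta$ with both arms of $z$ permuted. Let $\sigma_z^2$ be the $\Q$-expectation of $(\phi_z(\eta)-\phi_z(\hat\eta))^2$ on the event that each arm has at most $2r$ steps. Apply the last inequality to one arm at a time. By \eqref{eq:dir},
\[
\sum_z\sigma_z^2\lesssim r^3kT^{5/6}.
\]

Given $(h,S)$, the restrictions of $g$ and $\tilde L$ to $\Gamma_z$ are independent. Under $\Q$ the pair $(\eta,\hat\eta)$ is exchangeable. So the conditional error at $z$ is at most
\[
\E_\Q\big[|\phi_z(\eta)^2-\phi_z(\hat\eta)^2|\one_{A_z}\big]\le2\sigma_z\,\P(A_z\mid h,S)^{1/2},
\]
where on the left $g$ is sampled independently of $\eta$. Sum over $z$ and average over $(h,S)$. Cauchy--Schwarz and \eqref{eq:mass} bound the total by $\tO(r^{5/2}T^{11/12}k)\lesssim Tk/r$.
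\end{proof}

\subsection{The contribution of one rectangle}
Fix integers $1\le\alpha,\beta\le\bar D$ and let $B=z+[0,\alpha]\times[0,\beta]$. Consider three objects: the leftmost edge of the top side of $B$, the lowest edge of its right side, and the vertex $\NE$. Let $\mathcal F^\epsilon$ be the event that all three are pivotal when the lower left cell of $B$ is given weight $\epsilon\in\{0,1\}$. Put $K_z=\one_{\mathcal F^0}-\one_{\mathcal F^1}$. Averaging over the weight of that cell gives
\begin{equation}\label{eq:K}
\E F^D_t=-p(1-p)\sum_{\alpha,\beta\le\bar D}\ \sum_{z:\,z_2=t-\beta}\E K_z .
\end{equation}
If $\delta(z)\ge2$, that weight has no effect on the optimal paths, so $K_z=0$.

Define $\chi$ in the same way as $K_z$, but with $\max_B(L+g)$ in place of $G$. It is a function of the increments of $L$ on the left and bottom sides, the increments of $g$ on the top and right sides, and the weights in $B$. Let $m(\alpha,\beta)$ be its mean when all these variables are independent, with Bernoulli$(u)$ increments.

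\begin{lemma}\label{lem:rect}
Uniformly in $\alpha,\beta\le\bar D$,
\[
\sum_{z\text{ central}}\E K_z=Tk\big(m(\alpha,\beta)+\tO(D^{-4})\big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the number of steps on an arm.} Let $A_z'\subset A_z$ be the event on which each of the four sequences has between $r-r^{3/4}$ and $r+r^{3/4}$ steps. We claim that w.o.p.\ $\delta(z)\le1$ implies $A_z'$.

By \eqref{eq:rec} there is a vertex $v$, $\lfloor r^{4/3}\sqrt k\rfloor$ rows below $z$, with $\delta(v)+\Delta(v,z)\le1$. By \eqref{eq:Delta}, the sides of $(v,z)$ differ by $\tO(r)$. If $z'$ is the end of an arm, the same two equations give $\delta(z')\le1+\Delta(v,z')\lesssim r^{2/3}$. Since $g$ has $r+\tO(\sqrt r)$ steps on each arm, $L$ has $r+\tO(r^{2/3})$. This proves the claim.

\emph{Step 2: moving the rectangle's sides along the arms.} For $j\ge0$, let $\zeta_1^j$ be the piece of the horizontal arm formed by its edges $j\bar D+1,\dots,j\bar D+\alpha$, together with the increments of $L$ and $g$ on them. Define $\zeta_2^j$ on the vertical arm in the same way, with $\beta$ edges.

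For $\mathbf j=(j_1,j_2)$, delete the pieces $\zeta_1^{j_1}$ and $\zeta_2^{j_2}$ from the increments along $\Gamma_z$ and close the gaps. Let $\cE^{\mathbf j}$ be the event that the resulting profile of $L+g$ is maximal at $z$. Since $G=\max_{\Gamma_z}(L+g)$, we have $K_z=\one_{\cE^{\mathbf0}}\chi$.

Reroute $\Gamma_z$ along the top and right sides of $B$ and apply Lemma \ref{lem:burke}(b). It shows that the following three families are independent:
\begin{itemize}
\item the values of $L$ on $\Gamma_z$;
\item the increments of $g$ on $\Gamma_z$ outside $B$;
\item the weights and the increments of $g$ inside $B$.
\end{itemize}
Hence the conditional mean of $\chi$, given all increments on $\Gamma_z$, is $\bar\chi(\zeta_1^0,\zeta_2^0)$ for a fixed function $|\bar\chi|\le1$. Write $\bar\chi^{\mathbf j}=\bar\chi(\zeta_1^{j_1},\zeta_2^{j_2})$. By Step 1, up to a negligible error,
\[
\sum_z\E K_z=\sum_z\E\big[\one_{A_z'}\one_{\cE^{\mathbf0}}\bar\chi^{\mathbf0}\big].
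\]

Let $J=\{j:\bar r/4\le j\bar D\le\bar r/2\}$. The law of $\hat\xi_z$ is unchanged if the first piece of an arm is moved to position $j$ and the other edges keep their order. So for the shuffled data, the last expectation is the same with any $\mathbf j\in J^2$ in place of $\mathbf0$. Two applications of Lemma \ref{lem:shuffle} give
\begin{equation}\label{eq:moved}
\sum_z\E K_z=\frac1{|J|^2}\sum_{\mathbf j\in J^2}\sum_z\E\big[\one_{A_z'}\one_{\cE^{\mathbf j}}\bar\chi^{\mathbf j}\big]+\tO(Tk/r).
\end{equation}

\emph{Step 3: a law of large numbers.} Put $U_z=|J|^{-2}\sum_{\mathbf j\in J^2}\bar\chi^{\mathbf j}$. Let $N_z$ be the event that $|U_z-m(\alpha,\beta)|>D^{-4}$, or that some piece with $j\in J$ carries more than $3D$ steps in total.

Fix four totals $q_i$ allowed by $A_z'$, and let the four sequences first be i.i.d.\ Bernoulli$(q_i/\bar r)$. Coupling with parameter $u$ gives $|\E U_z-m(\alpha,\beta)|=O(Dr^{-1/4})=O(D^{-5})$. The pieces are independent, and changing one changes $U_z$ by at most $2/|J|$. By the bounded differences and Chernoff inequalities, $N_z$ is negligible. It remains negligible after conditioning on the totals, since that event has probability at least $(\bar r+1)^{-4}$.

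This conditioned law is the law of the shuffled sequences. Lemma \ref{lem:shuffle} therefore gives $\sum_z\P(A_z'\cap N_z)\lesssim Tk/r$.

\emph{Step 4: the deleted pieces rarely matter.} Suppose that $N_z$ fails and that exactly one of $\cE^{\mathbf j}$ and $\{\delta(z)=0\}$ holds, for some $\mathbf j\in J^2$. Then $\delta(z)\le3D$. Also $\delta(v)\le3D$ for some $v\in\Gamma_z$ at $\ell^1$-distance at least $\bar r/4$ from $z$.

If $v$ is above $z$, use \eqref{eq:rec} to trace it back to the row of $z$. If it is below, follow a path attaining $g(v)$ up to that row. In both cases the deficit does not increase. By \eqref{eq:Delta}, the sides of this move satisfy $a\ge b/2-\tO(D)$, and its horizontal part is directed away from $z$. So $\rho_{3D}>r/10$ on the row of $z$. By Lemma \ref{lem:near}(a),(b), the expected number of such $z$ is $\tO(TkD^3r^{-1/2})\lesssim TkD^{-4}$.

We may now replace $\cE^{\mathbf j}$ by $\{\delta(z)=0\}$ in \eqref{eq:moved}, and then $U_z$ by $m(\alpha,\beta)$. Step 1 removes $A_z'$. Finally, Lemma \ref{lem:near}(c) gives $\sum_z\P\{\delta(z)=0\}=Tk(1+O(D^{-4}))$.
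\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:strip}]
Since $|K_z|\le\one\{\delta(z)\le1\}$, the vertices that are not central contribute $\tO(r^2k)$ to $\sum_z\E K_z$. By \eqref{eq:K} and Lemma \ref{lem:rect}, the required average is
\[
-(1+o(1))\sqrt k\,\Big(p\sum_{\alpha,\beta\le\bar D}m(\alpha,\beta)+\tO(D^{-2})\Big).
\]

For $a,b\le D$, take $\alpha=\lceil\bar a\rceil$ and $\beta=\lceil\bar b\rceil$. Couple the variables defining $m(\alpha,\beta)$ with the Poisson rectangle of Section \ref{sec:word}. Outside an event of probability $O(D^3k^{-1/2})$, the ones and the steps are the rounded Poisson points, no two of them share a row or column, and none is in the first row or column.

On this event, let $\delta$ and $\Delta$ refer to the Poisson configuration. Giving the lower left cell weight one does not change $L+g$ at $\NW$ or $\SE$. So $\chi=0$ unless $\delta(\NW)=\delta(\SE)=0$. Assume the latter.
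\begin{itemize}
\item If $\delta(\SW)=0$, the extra weight raises the maximum, and $\chi=\one\{\delta(\NE)=0\}$.
\item If $\delta(\SW)\ge1$, the maximum is unchanged. The deficit of $\NE$ becomes $\min\{\delta(\NE),\ \delta(\SW)+\Delta(\SW,\NE)-1\}$.
\end{itemize}
Since $\delta(\NE)\le\delta(\SW)+\Delta(\SW,\NE)$, we conclude that $\chi=\one_{E_1}-\one_{E_2}$. Thus
\[
p\sum_{\alpha,\beta\le\bar D}m(\alpha,\beta)=\int_0^D\!\!\int_0^D\big(\P_{a,b}(E_1)-\P_{a,b}(E_2)\big)\,da\,db+O(D^5k^{-1/2}).
\]
This tends to $c_*$, because $I_1$ and $I_2$ are finite by the next theorem.
\end{proof}

\section{Poisson model: The sign of the constant}\label{sec:poi}

\begin{theorem}\label{thm:sign}
We have $1/4\le I_1\le1$ and $I_2\le1/8$.
\end{theorem}

We use the Burke property of the Hammersley process \cite{AD,CaG}, which is the continuum form of Lemma \ref{lem:burke}. Take a unit Poisson process in $[0,a]\times[0,\infty)$ and an independent rate one Poisson counting process $N$. Put
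\begin{equation}\label{eq:gN}
g(v)=\max_{y\ge v_2}\{L(v,(a,y))-N(y)\}.
\end{equation}
Then the steps of $g$ along any down-right path form a rate one Poisson process. In particular, up to an additive constant, \eqref{eq:gN} realises the function $g$ of the Poisson rectangle for all $b$ at once.

\begin{proof}[Proof of the bounds on $I_1$]
Let $\varpi(b)$ be the probability that the difference of two independent rate one Poisson processes is nonnegative on $[0,b]$ and zero at $b$. With $C_n$ the Catalan numbers,
\[
\hat\varpi(a)=\int_0^\infty e^{-ab}\varpi(b)\,db=\sum_{n\ge0}\frac{C_n}{(2+a)^{2n+1}}=\frac{2+a-\sqrt{a^2+4a}}2 .
\]
On $E_1$, the deficit makes such an excursion along the bottom side and along the left side. By the Burke property these two events are independent. So $I_1\le\hat\varpi(0)^2=1$.

Suppose there are no points inside $B$ or on its horizontal sides. Then $L+g$ depends only on the height, and an excursion along the left side implies $E_1$. This event has probability $e^{-ab-2a}\varpi(b)$. Its mirror image has probability $e^{-ab-2b}\varpi(a)$, and their intersection has probability $e^{-ab-2a-2b}$. Since $\hat\varpi$ is convex, Jensen's inequality gives
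\[
I_1\ge\int_0^\infty2e^{-2a}\hat\varpi(a)\,da-\frac14\ge\hat\varpi(1/2)-\frac14=\frac14 .\qedhere
\]
\end{proof}

The bound on $I_2$ needs a refinement of Lemma \ref{lem:switch}.

\begin{lemma}\label{lem:mecke}
Fix $a$, and let $f\ge0$ be a function of the steps of $g$ on $[0,a]\times\{0\}$. Then
\[
\int_0^\infty\E\big[f;\ \Delta(0,(a,b))=0\big]\,db\le\E f .
\]
\end{lemma}

\begin{proof}
Use \eqref{eq:gN} and set $\psi_x(y)=L((x,0),(a,y))-N(y)$. The event in the integral says that $b$ maximises $\psi_0$.

For $y>b$, a path from $0$ to $(a,b)$ crosses every path from $(x,0)$ to $(a,y)$. Exchanging their ends gives
\[
\psi_x(y)-\psi_x(b)\le\psi_0(y)-\psi_0(b)\le0 .
\]
For almost every $b$, all the functions $\psi_x$ are constant near $b$. So each of them has a maximiser below $b$.

Consequently, adding a point to $N$ at $b$ leaves every $g(x,0)$ unchanged, and hence leaves $f$ unchanged. It also makes $b$ the supremum of the maximisers of $\psi_0$. At most one point of $N$ can be this supremum, so the Mecke formula gives the bound.
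\end{proof}

\begin{proof}[Proof of the bound on $I_2$]
Let $S_1$ and $\Lambda_1$ count the steps of $g$ and of $L$ along the bottom side. On $E_2$, the process $1+S_1-\Lambda_1$ is nonnegative on $[0,a]$ and zero at $a$. Let $f_a$ be the conditional probability of this event given $S_1$. Define $f_b'$ in the same way on the left side.

The steps of $L$ on these two sides are independent of each other, of $g$ and of the interior points. So
\[
\P_{a,b}(E_2)\le\E\big[f_af_b';\ \Delta(\SW,\NE)=0\big].
\]
Use $f_af_b'\le(f_a^2+f_b'^2)/2$, symmetry and Lemma \ref{lem:mecke} to get $I_2\le\int_0^\infty\E f_a^2\,da$.

Let $\Lambda_1'$ be an independent copy of $\Lambda_1$. The walk $(1+S_1-\Lambda_1,\,1+S_1-\Lambda_1')$ starts at $(1,1)$. It makes each of the jumps $(1,1)$, $(-1,0)$, $(0,-1)$ at rate one. The number $\E f_a^2$ is the probability that it stays in $\Z_+^2$ up to time $a$ and is at the origin at that time.

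After integration in $a$, a trajectory with $l$ jumps contributes $3^{-l-1}$. Prefixing the jump $(1,1)$ turns these trajectories into the nonempty walks in $\Z_+^2$ from the origin to itself. By Kreweras' formula \cite{Kr,BM}, there are $4^n(3n)!/((n+1)!(2n+1)!)$ such walks of length $3n$. By Gauss's summation theorem,
\begin{align*}
\sum_{n\ge0}\frac{4^n(3n)!}{27^n(n+1)!(2n+1)!}
&=\sum_{n\ge0}\frac{(1/3)_n(2/3)_n}{(2)_n(3/2)_n}
=\frac94\Big({}_2F_1\big(-\tfrac23,-\tfrac13;\tfrac12;1\big)-1\Big)\\
&=\frac94\Big(\frac{\Gamma(1/2)\Gamma(3/2)}{\Gamma(7/6)\Gamma(5/6)}-1\Big)=\frac98 .
\end{align*}
Removing the term $n=0$ gives $I_2\le1/8$.
\end{proof}

\appendix

\section{Near maximisers and the Burke property}\label{app:A}

\begin{proof}[Proof of Lemma \ref{lem:near}]
W.o.p.\ $S(k^{12})>2k^{11}$, and then $\cA_m\subset[0,k^{12}]$.

Cut the positive integers into blocks of $\lceil\bar\lambda\rceil$ sites, where $\log^4k\le\lambda\le k^3$. W.o.p.\ the number of steps of $S$ in each block is within $\sqrt\lambda\log k$ of its mean. In this range, changing the number by $e\le\sqrt\lambda/\log^2k$ changes its binomial probability by a factor of at most $2$. Adding or removing $e$ uniformly chosen steps maps a uniform configuration to a uniform configuration. This gives the following principle.

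Suppose a rule selects a block on an event $E$. Suppose also that every way of adding $e$ steps to that block gives a configuration in $E'$ for which the rule selects the same block. Then $\P(E)\le2\P(E')$, up to a negligible term. The same holds for removing steps.

Let $x^*=\min\cA_0$. Add $e$ steps to a block on the right of $x^*$, or remove $e$ steps from a block on its left. In both cases $x^*$ is unchanged, and so are the deficits between $x^*$ and the block. The deficits beyond the block increase by exactly $e$. We treat each side of $x^*$ separately.

(a) Take $\lambda=(m+1)^2\log^4k$ and $e=m+1$. Let $K$ be the number of blocks on the given side that meet $\cA_m$. On $\{K\ge j+2\}$, select the block just beyond the $j$th of them, counted from $x^*$. After the modification, $K\in\{j,j+1\}$. So $\P\{K\ge j+2\}\le\frac23\P\{K\ge j\}$, up to a negligible term. Hence $K\le\log^2k$ w.o.p.

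(b) Take $\lambda=y/5$; if this is below $\log^4k$ the claim is trivial. Select the first block lying entirely on the given side of $x^*$, and let $Z$ be the least deficit beyond it. If $\rho_m>y$, then $Z\le m$ on one of the sides. The principle gives $\P\{Z\le m\}\le2\P\{e\le Z\le m+e\}$, up to a negligible term. Average over $e\le\sqrt\lambda/\log^2k$.

(c) Lemma \ref{lem:switch} gives $\E|P|=\sqrt k$. If $x\in\cA_0$, then either $x+1\in P$ or $S$ has a step at $x+1$. By (a), the second case occurs $\tO(1)$ times w.o.p.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:burke}]
A cell of weight $\omega$ with incoming increments $(I,J)$ has outgoing increments $(M-J,M-I)$, where $M=\max\{I,J,\omega\}$. So $(1,1)$ becomes $(0,0)$, the pair $(0,0)$ becomes $(1,1)$ with probability $p$, and the other pairs are fixed. Since $u^2=p(1-u)^2$, the product Bernoulli$(u)$ law is preserved. Flipping corners one at a time proves (a).

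For (b), the increment $g(x,t-1)-g(x,t)$ equals one exactly when row $t$ has a one to the right of $x$ and before the next step of $S$. This has probability $(1-u)p/(u+p-up)=u$, and it depends only on variables to the right of $x$. Start at an arbitrarily large $x$ and flip cells leftwards. This proves (b) for paths within rows $t-1$ and $t$. Repeat the argument on each lower row.
\end{proof}

\section{Basic estimates for the passage times}\label{app:B}

We quote two facts, both in the form recorded in \cite{KLM}. First, by \cite{BDJ}, the longest increasing subsequence $\ell_N$ of a uniform permutation of size $N$ satisfies
\begin{equation}\label{eq:bdj}
\P\{|\ell_N-2\sqrt N|\ge\lambda N^{1/6}\}\le Ce^{-c\lambda^{3/5}}.
\end{equation}
Second, by Talagrand's inequality, a passage time $L$ of the word model with median $M$ satisfies
\begin{equation}\label{eq:tal}
\P\{|L-M|\ge\lambda\}\le4e^{-\lambda^2/(8(M+\lambda))}.
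\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:rough}]
Inequality \eqref{eq:alex} is a version of Alexander's bound \cite{Al}. Let $2N=qn$. Cut a maximal path to $(N,N)$ at the antidiagonals $x+y=n,2n,\dots$, losing weight at most $q$. There are at most $(n+1)^q$ choices of cutting points. For each choice, the sum of the $q$ passage times has mean at most $\frac q2\E L(n,n)$, by symmetry and superadditivity. It is subgaussian with variance proxy $N/2$. Hence
\[
\E L(N,N)\le q+\tfrac q2\E L(n,n)+\sqrt{Nq\log(n+1)} .
\]
Divide by $N$ and let $q\to\infty$.

(a) By \eqref{eq:mean} and \eqref{eq:tal}, it suffices to bound the mean from below. We compare with a permutation, as in \cite{KLM}. Suppose first that $a,b\le k^{1/4}$, and let $N$ be the number of letters common to the two subwords. Then $ab(1-k^{-1/4})\le\E N\le ab$. Also $\operatorname{Var}N\le\E N$, by negative correlation.

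Given $N$, the first occurrences of these letters in the two subwords are related by a uniform permutation. So \eqref{eq:bdj} gives $\E L\ge2\sqrt{ab}-O(1+\sqrt{a+b})$. For a larger box, apply this to $\lceil(a+b)k^{-1/4}\rceil$ equal boxes along its diagonal. Rounding costs $O(1)$ per box.

(b) Put $x=\bar a$ and $t=\bar b$. By (a),
\[
L(x,t)-S(x)=b-(\sqrt a-\sqrt b)^2+\tO(k^{-1/8}(a+b)).
\]
Compare with $x=t$.

(c) We bisect the path, as in Newman's straightness argument \cite{Ne}. A piece with sides $(a,b)$ has size $l=a+b$ and slope $\sigma=(a-b)/l$. Then $2\sqrt{ab}=l\sqrt{1-\sigma^2}$, and $\sqrt{1-\sigma^2}$ has second derivative at most $-1$.

Split a piece of size $l\ge1$ into two pieces with sizes in $[l/3,2l/3]$. Passage times add along the path. So by (a), their slopes differ from $\sigma$ by $\tO(l^{-1/4}+k^{-1/16})$. There are $O(\log k)$ generations, so every piece of size $l$ has slope $\tO(l^{-1/4}+k^{-1/20})$. Any segment of the path is a union of $O(\log k)$ such pieces and two segments of size at most one. This gives the bound on $|a-b|$.

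If $a\le1$, that bound forces $b\lesssim1$. The last claim then follows from (a).
\end{proof}

\begin{proof}[Proof of \eqref{eq:kpz}]
Realise the ones as the cells occupied by a Poisson process of intensity $-\log(1-p)$. W.o.p.\ a box with sides $(a,b)$ contains $N$ points, with $\sqrt N=\sqrt{ab}+\tO(1)$. By \eqref{eq:bdj}, their longest increasing chain satisfies \eqref{eq:kpz}.

This chain is at least as long as $L(v,v')$. It exceeds $L(v,v')$ by at most the number of points that share a row or column of cells with another point. In a box with sides $(T^2,T)$, the expected number of rows and columns holding two or more points is $O(T^5k^{-1/2})$. Different rows are independent, and so are different columns. Hence w.o.p.\ there are $\tO(1)$ such points.
\end{proof}

\end{document}
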